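\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\Ch}{\operatorname{Ch}}

\begin{document}
\title[Subvarieties of geometric genus zero]{Subvarieties of geometric genus
zero on generic hypersurfaces of degree at least $n+5\sqrt n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a desingularized subvariety of a very general hypersurface of
degree $d$ in complex projective $n$-space. For $a\geq0$ and
$d+a\geq n+5\sqrt n$ we determine exactly when $h^0(\omega_Y(a))=0$. This
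happens if and only if $a=0$ and the subvariety is covered by rational normal
curves, or $a=1$ and it is covered by lines.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to decide which subvarieties of a very general
hypersurface $X_F\subseteq\PP^n$ of degree $d$ have geometric genus zero.
Let $Y_F$ be a desingularization of a $k$-dimensional subvariety and let
$a\geq0$. Clemens \cite{C} proved that if $h^0(\omega_{Y_F}(a))=0$ and
\begin{equation}
d+a\geq\max\left\{\frac{7n-3k-3}{4},\frac{3n-k+1}{2}\right\},\qquad
\frac{d(d+1)}2\geq3n-k-1,  \label{clemens}
\end{equation}
then the subvariety lies in the union of the lines on $X_F$. We work under
the single inequality $d+a\geq n+5\sqrt n$. In this range lines are no longer
the only source of exceptions, and rational normal curves take their place. We
also obtain an equivalence instead of a containment: the subvariety must
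itself be covered by these curves.

Here is an outline. Let $Y_F$ move with $F$, and let $y$ be a general point,
with image $x\in\PP^n$. The first-order variations of $F$ under which the
subvariety continues to pass through $x$ form a space $T_y$ of codimension
$n-k$ in the space of forms of degree $d$. Any $n-k$ forms that are
independent modulo $T_y$ give, by adjunction, a non-zero section of
$\omega_{Y_F}(n+1)$. The problem is to choose the forms so that this section
has a large divisor of zeros, which can then be removed.

We first use products of many linear forms, in order to make the section
vanish on many hyperplane sections. It is the failure of this attempt that
brings curves into the picture. The theorems of Macaulay and Gotzmann show
that it can fail only if there is a curve $C_y$ through $x$, of degree less
than $\sqrt n/2$, whose hyperplane sections are base points of certain linear
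systems derived from $T_y$.

We then apply adjunction a second time, to the map $y\mapsto C_y$ into the
Chow variety, and we let $F$ move only in a suitable affine subspace. A
second-order argument shows that the curves $C_y$ then depend on fewer than
$3n/2$ parameters. The resulting differential form has a pole of order at most
about $3n/2$ along a Chow divisor, and the base points force a zero of higher
order along the same divisor. So the form is holomorphic. Since $x\in C_y$, it
is a form of top degree on $Y_F$ unless a component of $C_y$ lies in the
subvariety. The curves $C_y$ never have to be classified. Only those that lie
on $X_F$ matter, and a count of constants shows that these are rational normal
curves.

The use of $T_y$ and adjunction goes back to Ein \cite{E} and Voisin
\cite{V}. Differentiating a multiplication map of constant rank, as we do
twice in \S\ref{lifting}, is the device by which lines are found in \cite{C}
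and \cite[\S3]{CR}. Lemma \ref{constant} plays the role of Voisin's
integrability argument \cite{V}, as developed in \cite{C}, \cite{CR} and
\cite{P}.

Clemens and Ran \cite{CR} weakened the first inequality in \eqref{clemens} to
$d+a\geq(3n-k+1)/2$, and Pacienza \cite{P} treated subvarieties that are not
of general type. Abe \cite{A} refined the case $a=0$. Bastianelli and Pacienza
\cite{BP} extended the method to complete intersections and survey the
subject. For rational curves, Riedl and Yang \cite{RY} and Coskun and Riedl
\cite{CoR} showed that only lines occur when $d\geq3n/2$. To our knowledge,
all earlier results on the geometric genus in arbitrary codimension require
$d+a-n$ to be at least a fixed multiple of $n-k$.

\subsection{The formal setting}

We work over $\mathbb C$, with $n\geq3$ and $1\leq k\leq n-1$. Put
\[
M^r=H^0(\OO_{\PP^n}(r)),\qquad M^r_x=\{G\in M^r:G(x)=0\},\qquad
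S=M^d-\{0\},
\]
with $M^{-1}=0$. For a subspace $W\subseteq M^r$ and a form $P\in M^j$, let
$\Bs W$ be the set of common zeros of $W$ and let
\[
(W:P)=\{f\in M^{r-j}:Pf\in W\}.
\]
A linear form and the hyperplane that it defines are denoted by the same
letter. On a variety mapping to $\PP^n$, the twist $(a)$ refers to the
pull-back of $\OO_{\PP^n}(a)$. A \emph{rational normal curve} of degree
$e\geq1$ is an irreducible curve of degree $e$ that spans a $\PP^e$. A variety
is \emph{covered} by curves of a given kind if it contains such a curve
through its general point.

\subsection{Versal families}

\begin{definition}
A \emph{versal family of $k$-folds} consists of an \'etale map $S'\to S$ with
$S'$ irreducible, a smooth projective family $Y/S'$ with connected fibers of
dimension $k$, and a dominant morphism $x:Y\to\PP^n$ which maps each fiber
lying over $F\in S$ birationally onto a subvariety of $X_F$.
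\end{definition}

We write $Y_F$ for such a fiber. In \cite{C} the family is also required to be
$GL(n+1)$-equivariant. The dominance of $x$ is the only consequence of this
that we need.

Recall the standard reduction to versal families (\cite{V}, \cite[\S1]{CR}).
The Hilbert scheme has countably many components, so a subvariety of a very
general $X_F$ is a very general member of a family whose base dominates $S$.
If $d\geq3$, we cut the base down to a general slice transverse to the
$GL(n+1)$-orbits in $S$, translate the slice by $GL(n+1)$, and resolve
singularities. This gives a versal family. Each property considered below
either holds or fails over a dense open subset of the base. So it is enough to
treat the general member of a versal family.

For general $y\in Y$, with $x=x(y)$, let
\[
T_y\subseteq M^d
\]
be the image of $\ker dx_y$ under the differential of $Y\to S$. The map
$\ker dx_y\to T_y$ is an isomorphism, so $T_y$ has codimension $n-k$.
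Differentiating $F(x)=0$ gives $T_y\subseteq M^d_x$.

\subsection{The Main Theorem}

\begin{theorem}\label{MT}
Let $a\geq0$ and
\begin{equation}
d+a\geq n+5\sqrt n.  \label{range}
\end{equation}
Let $X_F\subseteq\PP^n$ be a very general hypersurface of degree $d$, and let
$Y_F$ be a desingularization of an irreducible subvariety of $X_F$ of
dimension $k\geq1$. Then
\[
h^0(\omega_{Y_F}(a))=0
\]
if and only if one of the following holds.

i) $a=0$ and the subvariety is covered by rational normal curves.

ii) $a=1$ and the subvariety is covered by lines.

\noindent In either case the degree $e$ of the covering curves satisfies
\begin{equation}
e(d-n-1)\leq n-3-k.  \label{ebound}
\end{equation}
\end{theorem}

Thus for $d\geq n+5\sqrt n$ a subvariety has geometric genus zero if and only
if it is uniruled, and all such subvarieties lie in one closed subset of
dimension at most $2n-2-d$. If in addition
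\[
2d\geq3n-k,
\]
then \eqref{ebound} forces $e=1$. For $k=1$ this last inequality is sharp,
since $X_F$ contains conics when $2d\leq3n-2$ (see the introduction of
\cite{CoR}).

Inequality \eqref{range} is weaker than the bound of Clemens and Ran as soon
as $n-k\geq10\sqrt n$. In smaller codimension their theorem reaches degrees
that ours does not. It is natural to ask whether the case $a=0$ of Theorem
\ref{MT} holds for every $d\geq n+2$. We do not prove this. Remark
\ref{barrier} explains where the term $\sqrt n$ comes from.

\subsection{A corollary of the proof}

One more unit of degree gives many canonical forms.

\begin{corollary}\label{MC}
Let $d\geq n+5\sqrt n+1$, and let $X_F$ and $Y_F$ be as in Theorem \ref{MT}.
Then either the subvariety is covered by rational normal curves, or the
canonical map of $Y_F$ is generically finite. In the second case
$p_g(Y_F)\geq k+1$.
\end{corollary}

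\subsection{Numerical conventions}

Pulling back from $\PP^k$ under a general projection shows that
$h^0(\omega_{Y_F}(a))\neq0$ for $a\geq k+1$. So from now on we assume
\eqref{range} and $-1\leq a\leq k$. The value $a=-1$ is needed only for
Corollary \ref{MC}. Put
\[
m=d+a-n-1,\qquad u=\lfloor\sqrt{2n}\rfloor,\qquad s=\lceil\sqrt{6n}\,\rceil,
\]
and let $\gamma$ be the largest integer less than $\sqrt n/2$. For $n\geq3$ we
have
\[
u+s+\gamma<4.37\sqrt n+1<5\sqrt n\leq m+1.
\]
Hence
\begin{equation}
u+s+\gamma\leq m\leq d-2.  \label{budget}
\end{equation}
In particular $d\geq3$.

\section{Conditions for attaching a curve to a versal family}\label{lifting}

\subsection{Adjunction in a family}

Let $U$ be \'etale over an affine space whose vector space of translations is
$E$. Let $V/U$ be a smooth projective family with an irreducible fiber $V_0$,
let $\psi:V\to\PP^N$ be a morphism, and put $L=\psi^*\OO(1)$. Let $q$ be the
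rank of $d\psi$ at a general point $y\in V_0$, and let $b=\dim\psi(V_0)$. The
image
\[
T^\psi_y\subseteq E
\]
of $\ker d\psi_y$ then has codimension $r=q-b$.

\begin{lemma}\label{adj}
There is a linear map
\[
\sigma:\textstyle\bigwedge^rE\longrightarrow
H^0(V_0,\Omega^b_{V_0}\otimes L^{q+1})
\]
with the following property. Locally on a dense open subset of $V_0$, the
section $\sigma(G_1\wedge\dots\wedge G_r)$ is the determinant of
$G_1,\dots,G_r$ in the vector bundle $E/T^\psi$ times a fixed nowhere
vanishing section. In a trivialization of $L$, the latter is a multiple of the
pull-back of a $b$-form on $\psi(V_0)$.
\end{lemma}

\begin{proof}
For general linear forms $c_0,\dots,c_q$ on $\PP^N$, let $\theta$ be the
pull-back to $V$ of
\[
\sum_j(-1)^jc_j\,dc_0\wedge\dots\wedge\widehat{dc_j}\wedge\dots\wedge dc_q
\in H^0(\Omega^q_{\PP^N}(q+1)).
\]
Lift the $G_i$ locally to vector fields on $V$, contract $\theta$ with these
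lifts, and restrict to $V_0$. The result does not depend on the lifts, because
$d\psi$ sends any $b+1$ vectors tangent to $V_0$ to dependent vectors. This
defines $\sigma$.

At a general $y\in V_0$, the form $\theta$ comes from a volume form on the
image of $d\psi_y$. That image is an extension of $E/T_y^\psi$ by
$d\psi_y(T_{V_0})$, and the assertion follows.
\end{proof}

\subsection{Filtration by a hyperplane}

We use the following case of the theorems of Macaulay and Gotzmann
(\cite{Go}, \cite{G}). Let $W\subseteq M^i$ have codimension $c\leq i$. Then
$M^1\cdot W$ has codimension at most $c$ in $M^{i+1}$. If equality holds, then
$M^j\cdot W$ has codimension $c$ in $M^{i+j}$ for all $j\geq0$. We also use
the elementary fact that a finite scheme of length $c$ imposes independent
conditions on forms of degree at least $c-1$.

For a subspace $W\subseteq M^w$, a non-zero $A\in M^1$ and $0\leq i\leq w$,
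put
\[
I_i(W,A)=(W:A^{w-i})+A\cdot M^{i-1}\subseteq M^i.
\]
The images of the spaces $A^{w-i}M^i$ filter $M^w/W$, and the graded pieces
are the spaces $M^i/I_i(W,A)$. So if $g(i)$ denotes the codimension of
$I_i(W,A)$, then
\begin{equation}
\sum_{i=0}^wg(i)=\operatorname{codim}W.  \label{sum}
\end{equation}
Part i) of the next lemma is a form of the classical relation between the
successive fundamental forms of a projective variety \cite{GH}, here a
projected Veronese variety.

\begin{lemma}\label{filt}
Let $W\subseteq M^w$ have codimension $c$, let $A$ be general, and write
$I_i=I_i(W,A)$.

i) $M^1\cdot I_i\subseteq I_{i+1}$ for $i<w$.

ii) If $1\leq c\leq w+1$, then $W+A^{w+1-c}M^{c-1}=M^w$.

iii) If $c\leq n$ and $w\geq s+1$, then $g(s+1)\leq\gamma$, and $\Bs I_{s+1}$
has at most $\gamma$ points.

iv) If $c\leq n$ and $w\geq s+1+\gamma$, then there is a subscheme $\Gamma$ of
length at most $\gamma$, supported in $\Bs I_{s+1}$, such that $I_w$ contains
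every form of degree $w$ vanishing on $\Gamma$.
\end{lemma}

\begin{proof}
i) Let $f\in(W:A^{w-i})$ and $B\in M^1$. The dimension of $(W:A^{w-i})$ is
locally constant at a general $A$. So $f$ extends to a holomorphic family
$f_t$ with $(A+tB)^{w-i}f_t\in W$. Differentiating at $t=0$ gives
\[
A^{w-i-1}\bigl((w-i)Bf+Af'\bigr)\in W.
\]
Hence $Bf\in I_{i+1}$. Multiples of $A$ lie in $I_{i+1}$ by definition.

ii) By i), once $g$ vanishes it stays zero. So \eqref{sum} gives $g(i)=0$ for
$i\geq c$, which is the assertion.

iii) By i) and Macaulay's theorem, if $g(j)\leq j$ then $g$ is non-increasing
from $j$ on. This happens for some $j\leq s+1$, since
$\sum_{j=0}^{s+1}(j+1)>n$. Put $\delta=g(s+1)$. Then $\delta\leq s+1$, and
$g(j)\geq\min\{j+1,\delta\}$ for every $j\leq s+1$. Therefore
\[
n\geq\delta(s+2)-\frac{\delta(\delta-1)}2.
\]
The right side increases for $0\leq\delta\leq s+1$, and at $\delta=\sqrt n/2$
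it exceeds $\frac12(\sqrt6-\frac14)n>n$. So $\delta\leq\gamma$. Any $\delta+1$
points impose independent conditions in degree $s+1$, so $\Bs I_{s+1}$ has at
most $\delta$ points.

iv) If $g(w)=0$, take $\Gamma$ empty. Otherwise $g$ is non-increasing on
$[s+1,w]$, with values between $1$ and $\gamma$. So $g(i)=g(i+1)$ for some $i$
with $s+1\leq i<w$. By i) and the theorems of Macaulay and Gotzmann, the ideal
generated by $I_i$ has codimension $g(i)$ in all degrees $\geq i$. It
therefore defines a scheme $\Gamma$ of length $g(i)$, and in degree $w$ it
agrees with the ideal of $\Gamma$. By i), its part of degree $w$ lies in $I_w$,
and $\Bs I_i\subseteq\Bs I_{s+1}$.
\end{proof}

\subsection{Versal families, the first alternative}

Let $Y/S'$ be a versal family of $k$-folds.

\begin{definition}
Let $s+1\leq w\leq d$, let $P\in M^{d-w}$ be non-zero, and let $y\in Y$ be
general. An irreducible curve $C\subseteq\PP^n$ is \emph{$P$-distinguished} at
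$y$ if $x(y)\in C$ and
\[
C\cap A\subseteq\Bs I_{s+1}\bigl((T_y:P),A\bigr)
\]
for general $A\in M^1$.
\end{definition}

\begin{proposition}\label{first}
Suppose that $h^0(\omega_{Y_F}(a))=0$ for general $F$. Then there are $w$ and
$P$ such that there is a $P$-distinguished curve at the general point of $Y$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Fix a general $Q\in M^{d-u}$. For general $y\in Y$, with
$x=x(y)$, put
\[
T'_y=T_y+Q\cdot M^u_x\subseteq M^d_x,\qquad K_y=(T_y:Q).
\]
Since $Q(x)\neq0$, the space $K_y$ is the kernel of the map
$M^u_x\to M^d/T_y$ given by multiplication by $Q$. The rank of this map is
locally constant at $Q$. So for any $Q'\in M^{d-u}$, an element $f\in K_y$
extends to a family $f_t\in M^u_x$ with $(Q+tQ')f_t\in T_y$. Differentiating
gives $Q'f\in T'_y$. Thus
\begin{equation}
K_y\cdot M^{d-u}\subseteq T'_y.  \label{ideal}
\end{equation}
The codimension of $K_y$ in $M^u$ is at most $n-k<\binom{u+2}2$. A surface
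imposes at least $\binom{u+2}2$ conditions on forms of degree $u$, as one sees
by projecting it onto a plane. So
\[
Z_y=\Bs K_y
\]
has dimension at most one.

\emph{Step 2.} Let $F$ be general. Lemma \ref{adj}, applied to $\psi=x$, gives
a map
\[
\sigma:\textstyle\bigwedge^{n-k}M^d\to H^0(\omega_{Y_F}(n+1)).
\]
Let $l=\dim T'_y/T_y$ and $\rho=n-k-l$, and choose general
$f_0,\dots,f_l\in M^u$. For $G=G_1\wedge\dots\wedge G_\rho$ with $G_i\in M^d$,
put
\[
\sigma'(G)=\sum_{j=0}^l(-1)^jf_j\,
\sigma\bigl(Qf_0\wedge\dots\wedge\widehat{Qf_j}\wedge\dots\wedge Qf_l\wedge
G\bigr)\in H^0(\omega_{Y_F}(n+1+u)).
\]
At a point $y$ with $f_0(x)\neq0$, its value is that of
$f_0\,\sigma(Qf'_1\wedge\dots\wedge Qf'_l\wedge G)$, where
\[
f'_j=f_j-\frac{f_j(x)}{f_0(x)}f_0\in M^u_x.
\]
For general $y$ the forms $Qf'_j$ give a basis of $T'_y/T_y$. So on a dense
open subset of $Y_F$ that does not depend on $G$, the section $\sigma'(G)$
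vanishes exactly where the $G_i$ are dependent modulo $T'_y$.

\emph{Step 3.} Put $v=m-u$. Choose general linear forms $A_d,\dots,A_{v+1}$,
and for $v\leq w\leq d$ put
\[
P_w=A_dA_{d-1}\cdots A_{w+1}\in M^{d-w}.
\]
The spaces $P_wM^w$ increase with $w$, and $P_dM^d=M^d$. Let $\rho_w$ be the
dimension of the image of $P_wM^w$ in $M^d/T'_y$ for general $y$. Choose
$G_1,\dots,G_\rho$, independent modulo $T'_y$ for general $y\in Y_F$, so that
for each $w$ the first $\rho_w$ of them lie in $P_wM^w$. Then
$\sigma'(G)\neq0$.

For $v<w\leq d$ consider the following condition.
\begin{enumerate}
\item[$(*_w)$] For general $y\in Y$ and general $A\in M^1_{x(y)}$, the image of
$P_wA\cdot M^{w-1}$ in $M^d/T'_y$ has dimension less than $\rho_{w-1}$.
\end{enumerate}
The pairs $(y,A)$ with $A(x(y))=0$ form an irreducible variety. Since $F$ and
$A_w$ are general, each component of the divisor $\{A_w=0\}$ on $Y_F$ contains
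points $y$ for which $(y,A_w)$ is a general such pair. If $(*_w)$ holds, then
$G_1,\dots,G_{\rho_{w-1}}$ are dependent modulo $T'_y$ at these points. So
$\sigma'(G)$ vanishes on the divisor.

These $d-v$ divisors are reduced and have no common component. If $(*_w)$ held
for every $w$, we could divide $\sigma'(G)$ by $A_d\cdots A_{v+1}$. This would
give a non-zero section of
\[
\omega_{Y_F}\bigl(n+1+u-(d-v)\bigr)=\omega_{Y_F}(a),
\]
contrary to the hypothesis. So $(*_w)$ fails for some $w>v$. Fix this $w$ and
put $P=P_w$. By \eqref{budget} we have $w\geq s+1+\gamma$.

\emph{Step 4.} Fix a general $y\in Y$ and put
\[
W=(T'_y:P)\subseteq M^w_x.
\]
Its codimension in $M^w$ is at most $n-k$. Since $(*_w)$ fails, there is a
non-zero $A_0\in M^1_x$ at which the dimension of $I_w(W,A)=W+A\cdot M^{w-1}$
takes its generic value. Therefore, in the Grassmannian,
\begin{equation}
\lim_{A\to A_0}I_w(W,A)=W+A_0\cdot M^{w-1}\subseteq M^w_x.  \label{limit}
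\end{equation}
By \eqref{ideal} and the inequality $u\leq s+1$, the space $I_{s+1}(W,A)$
contains $K_y\cdot M^{s+1-u}$. So
\[
\Bs I_{s+1}(W,A)\subseteq Z_y\cap A.
\]

We claim that some irreducible curve $C\subseteq Z_y$ through $x$ satisfies
$C\cap A\subseteq\Bs I_{s+1}(W,A)$ for general $A$. Since
$(T_y:P)\subseteq W$, such a curve is $P$-distinguished, so the claim proves
the proposition.

Suppose that the claim is false. For an irreducible curve $C$, the pairs
$(p,A)$ with $p\in C\cap A$ form an irreducible variety which is generically
finite over the space of hyperplanes. So for general $A$, the set
$\Bs I_{s+1}(W,A)$ misses every component of $Z_y$ through $x$ that is a
curve. It also misses the isolated points of $Z_y$. Hence it lies in a fixed
closed set $Z'$ with $x\notin Z'$.

Choose a sequence of general linear forms $A^{(\nu)}$ tending to $A_0$, and
let $\Gamma_\nu$ be the schemes given by Lemma \ref{filt}iv). After passing to
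a subsequence, we may assume that $\Gamma_\nu$ is supported at points
$p_{\nu,j}$, that its length $\lambda_j$ at $p_{\nu,j}$ does not depend on
$\nu$, and that $p_{\nu,j}$ tends to a point of $Z'$. As this point is not
$x$, there are linear forms $B_{\nu,j}$ vanishing at $p_{\nu,j}$ which
converge to a form not vanishing at $x$. Take $B\in M^1$ with $B(x)\neq0$. The
form
\[
B^{\,w-\sum\lambda_j}\prod_jB_{\nu,j}^{\lambda_j}
\]
vanishes on $\Gamma_\nu$, so it lies in $I_w(W,A^{(\nu)})$. Its limit does not
vanish at $x$. This contradicts \eqref{limit}.
\end{proof}

\section{Variation of the distinguished curve}\label{variation}

\subsection{The Chow map}

In this section and in \S\ref{chow} we assume the conclusion of Proposition
\ref{first}, and we fix $w$ and $P$. We abbreviate
\[
I_i(y,A)=I_i\bigl((T_y:P),A\bigr).
\]
Let $C_y$ be the union of all the $P$-distinguished curves at $y$. By Lemma
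\ref{filt}iii) it is a reduced curve of degree $\varepsilon$ with
\[
1\leq\varepsilon<\sqrt n/2.
\]
Each of its components passes through $x(y)$.

Let $\Ch_y(A,B)$ be the Chow form of $C_y$. It is a polynomial in two linear
forms $A$ and $B$, and it vanishes when $C_y$ meets $\{A=B=0\}$. If $A$ is
transverse to $C_y$, then up to a non-zero factor independent of $B$,
\begin{equation}
\Ch_y(A,B)=\prod_{p\in C_y\cap A}B(p).  \label{product}
\end{equation}
No choices enter the definition of $C_y$ once $P$ is fixed, so $y\mapsto\Ch_y$
is a rational map from $Y$ to a projective space. After blowing up $Y$ and
shrinking $S'$, we may assume that it is a morphism
\[
\psi:Y\to\PP^N.
\]
This changes neither $T_y$ at general points nor the spaces
$H^0(\omega_{Y_F}(a))$. Put $L=\psi^*\OO(1)$. Each pair $A,B$ defines a section
$\Ch(A,B)$ of $L$. By continuity, for every $y\in Y$ the point $\psi(y)$ is
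the Chow form of an effective $1$-cycle passing through $x(y)$.

\subsection{The second-order argument}

Fix a general $A\in M^1$ and a general point of $S'$, lying over $F$. Put
\[
E=PA^{w-s}M^s\subseteq M^d,
\]
and let $Y^E$ be the part of $Y$ that lies over the affine space $F+E$. It
contains $Y_F$. A general point of $Y_F$ is a general point of $Y$. So all the
ranks considered below are constant near it, including the ranks of $dx$ and
$d\psi$ on $Y^E$.

\begin{lemma}\label{constant}
Let $y\in Y_F$ be general. Near $y$, the subspace $I_{s+1}(y',A)$ is constant
as $y'$ moves in the fiber of $x:Y^E\to\PP^n$ through $y$.
\end{lemma}

\begin{proof}
The map $Y\to S$ identifies a neighborhood of $y$ in the fiber of
$x:Y\to\PP^n$ with a submanifold $\Sigma\subseteq M^d$ through $F$. The
tangent space to $\Sigma$ at $y'$ is $T_{y'}$. Put
\[
E^+=PA^{w-s-1}M^{s+1}\supseteq E.
\]
The spaces $T_{y'}\cap E^+$ and $T_{y'}\cap E$ have constant dimension near
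$y$. So $\Sigma^+=\Sigma\cap(F+E^+)$ is a manifold with tangent spaces
$T_{y'}\cap E^+$, and the projection
\[
\Sigma^+\longrightarrow E^+/E\cong M^{s+1}/A\cdot M^s,\qquad
F'\longmapsto F'-F,
\]
has constant rank. Locally its image is therefore a manifold. The tangent
space to this manifold at the image of $y'$ is $I_{s+1}(y',A)/A\cdot M^s$.
Hence $I_{s+1}(y',A)$ depends only on the image of $y'$. The fiber of the
projection through $y$ is $\Sigma\cap(F+E)$, which is the fiber in the
statement.
\end{proof}

\subsection{A count of parameters}

Recall that an irreducible curve of degree $\delta$ spans a linear space of
dimension at most $\delta$.

\begin{lemma}\label{count}
If $e\leq\delta$, the irreducible reduced curves of degree $\delta$ in $\PP^e$
depend on at most $2\delta^2$ parameters.
\end{lemma}

\begin{proof}
We may assume $e\geq2$. Consider an irreducible family of such curves. In
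general coordinates, the first three coordinates map its general member
birationally onto a plane curve of degree $\delta$. This plane curve
determines the normalization and the line bundle $\OO(1)$ on it. Each of the
other $e-2$ coordinates is a section of that line bundle, whose space of
sections has dimension at most $\delta+1$. So the family has dimension at most
\[
\frac{\delta(\delta+3)}2+(\delta-2)(\delta+1)\leq2\delta^2.\qedhere
\]
\end{proof}

\begin{corollary}\label{rank}
The rank $q$ of the differential of $\psi|_{Y^E}$ at a general point of $Y_F$
is less than $3n/2$.
\end{corollary}

\begin{proof}
Let $y'$ move near $y$ in the fiber of $x:Y^E\to\PP^n$. The components
$C^j_{y'}$ of $C_{y'}$ vary holomorphically. The points of $C^j_{y'}\cap A$ lie
in the finite set $\Bs I_{s+1}(y',A)$, which is constant by Lemma
\ref{constant}. So these points do not move.

A general hyperplane section of an irreducible curve spans a hyperplane in the
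span of the curve. Since $x\in C^j_{y'}$ and $x\notin A$, the span of
$C^j_{y'}$ is the span of $x$ and $C^j_{y'}\cap A$. So it does not move either.
By Lemma \ref{count}, the rank of $d\psi$ along the fiber is at most
$2\sum_j(\deg C^j_y)^2\leq2\varepsilon^2$. Therefore
$q\leq n+2\varepsilon^2<3n/2$.
\end{proof}

\section{Holomorphic forms from the Chow map}

\subsection{Divisibility by the Chow form}\label{chow}

Put $b=\dim\psi(Y_F)$. The map $x$ sends the fiber of $\psi$ through a general
point $y$ into the curve $C_y$, and $x$ is birational on $Y_F$. So there are
two possibilities:
\begin{enumerate}
\item[(I)] $b=k$;
\item[(II)] $b=k-1$, and $x(Y_F)$ is covered by curves of degree less than
$\sqrt n/2$, namely the images of the components of the fibers of
$\psi|_{Y_F}$.
\end{enumerate}

\begin{proposition}\label{form}
There is a non-zero section
\[
\alpha\in H^0(Y_F,\Omega^b_{Y_F}\otimes L^{-1})
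\]
which, at a general point, is a multiple of the pull-back of a $b$-form on
$\psi(Y_F)$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{adj} to $\psi:Y^E\to\PP^N$. It gives
\[
\sigma:\textstyle\bigwedge^rE\to H^0(\Omega^b_{Y_F}\otimes L^{q+1}),\qquad
r=q-b.
\]
It is enough to find a non-zero section in the image of $\sigma$ that is
divisible by $\Ch(A,B)^{q+2}$ for some $B$.

Identify $E$ with $M^s$ by means of multiplication by $PA^{w-s}$. For general
$y\in Y_F$ we then have two subspaces of $M^s$,
\[
T^\psi_y\qquad\text{and}\qquad T^0_y=(T_y:PA^{w-s}).
\]
The space $\ker d\psi_y$ is tangent to a fiber of $\psi$, which $x$ maps into
a curve. So $dx$ has rank at most one on it. It follows that
$T^\psi_y\cap T^0_y$ has codimension at most one in $T^\psi_y$.

For $0\leq i\leq s$, put $J_i=I_i(T_y^\psi,A)$ and let $g_i$ be its
codimension in $M^i$. By \eqref{sum} we have $\sum g_i=r$. By \eqref{sum}
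again, replacing $T^\psi_y$ by $T^\psi_y\cap T^0_y$ changes $J_i$ for at most
one value of $i$, which we call exceptional. For every other $i$,
\[
J_i\subseteq I_i(T^0_y,A)=I_i(y,A).
\]
By Lemma \ref{filt}i) we have
$\Bs I_i(y,A)\supseteq\Bs I_{s+1}(y,A)\supseteq C_y\cap A$. So for every
non-exceptional $i$, all the forms in $J_i$ vanish on $C_y\cap A$.

Call $i$ \emph{good} if it is not exceptional and $g_i\leq i$. For good $i$ we
have $1\leq\varepsilon\leq g_i\leq i$, since otherwise $g_i+1$ of the points of
$C_y\cap A$ would impose independent conditions on $M^i$. So the evaluations
at the $\varepsilon$ points of $C_y\cap A$ are independent linear functionals
on $M^i/J_i$.

Let $Y^\circ\subseteq Y_F$ be a dense open subset on which all of this holds,
on which the $g_i$ and the exceptional index are constant, $A$ is transverse
to $C_y$, and the description of $\sigma$ in Lemma \ref{adj} is valid. Now
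choose a general $B\in M^1$.

For each $i$, choose $g_i$ forms in $M^i$ which give a basis of $M^i/J_i$ at a
general point of $Y^\circ$. For good $i$, Lemma \ref{filt}ii), applied to
$J_i\subseteq M^i$ and the linear form $B$, allows us to choose them all
divisible by $B^{i+1-g_i}$. Multiply the forms chosen in degree $i$ by
$A^{s-i}$, and let $G\in\bigwedge^rM^s$ be the wedge product of the $r$ forms
so obtained. Then $\sigma(G)\neq0$.

With respect to the filtration by powers of $A$, the matrix of these forms in
$M^s/T^\psi$ is block triangular. So locally on $Y^\circ$, the section
$\sigma(G)$ is a nowhere vanishing section times the product of the
determinants of the chosen forms in the bundles $M^i/J_i$. For good $i$,
compute this determinant in a local frame of $(M^i/J_i)^*$ that begins with
the evaluations at the points $p\in C_y\cap A$. The row belonging to $p$ is
divisible by $B(p)^{i+1-g_i}$. By \eqref{product}, the section $\sigma(G)$ is
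therefore divisible on $Y^\circ$ by $\Ch(A,B)^\kappa$, where
\[
\kappa=\sum_{i\text{ good}}(i+1-g_i)
\geq\sum_{i=0}^s(i+1-g_i)-(s+1)=\binom{s+1}2-r.
\]
Here we used that the exceptional term is at most $s+1$ and that the other
omitted terms are not positive. Now $\binom{s+1}2\geq3n+2$, and
$r\leq q<3n/2$ by Corollary \ref{rank}. So $\kappa\geq q+2$.

It remains to see that every component of the divisor of $\Ch(A,B)$ on $Y_F$
meets $Y^\circ$. The polynomial $\Ch_y(A,\cdot)$ vanishes identically only if
$A$ contains a component of the cycle $\psi(y)$. For each $y$ this is a
condition of codimension at least two on $A$. As $A$ is general, it holds only
on a subset of codimension at least two in $Y_F$. Hence for general $B$, the
section $\Ch(A,B)$ does not vanish identically on any of the finitely many
prime divisors in $Y_F-Y^\circ$. So $\alpha=\sigma(G)/\Ch(A,B)^{q+2}$ is
holomorphic on all of $Y_F$.
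\end{proof}

\subsection{Curves of small degree on $X_F$}

\begin{lemma}\label{small}
Let $d\geq n+5\sqrt n-1$ and let $F$ be general. Every irreducible curve on
$X_F$ of degree less than $\sqrt n/2$ is a rational normal curve. The rational
normal curves of degree $e$ on $X_F$ depend on at most $n-4-e(d-n-1)$
parameters.
\end{lemma}

\begin{proof}
Let $C$ be an irreducible curve of degree $\delta<\sqrt n/2$ spanning a
$\PP^e$ with $e<\delta$. By Lemma \ref{count}, such curves depend on at most
\[
(e+1)(n-e)+2\delta^2\leq\delta n+2\delta^2
\]
parameters. A general hyperplane section of $C$ imposes at least
$\min\{j+1,\delta\}$ conditions on forms of degree $j$. Summing over $j\leq d$
shows that $C$ imposes at least $\delta(d+1)-\delta(\delta-1)/2$ conditions on
forms of degree $d$. If the general $X_F$ contained such a curve, we would get
\[
d+1-n\leq\frac{5\delta}2<\frac54\sqrt n,
\]
which is false. So $e=\delta$ for every curve on $X_F$ of degree
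$\delta<\sqrt n/2$.

The rational normal curves of degree $e$ in $\PP^n$ depend on $(n+1)(e+1)-4$
parameters, and each imposes $ed+1$ conditions. This gives the second
assertion.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{MT}]
Suppose first that i) or ii) holds. A general member of a covering family of
the curves lifts to a free rational curve on $Y_F$. The degree of
$\omega_{Y_F}(a)$ on it is at most $-2+ae<0$. So $h^0(\omega_{Y_F}(a))=0$. The
covering family has dimension at least $k-1$, and Lemma \ref{small} gives
\eqref{ebound}.

Conversely, suppose that $h^0(\omega_{Y_F}(a))=0$. We may assume that $Y_F$ is
a general member of a versal family. Then Propositions \ref{first} and
\ref{form} apply. For a new general choice of linear forms $A$ and $B$, put
\[
\beta=\Ch(A,B)\,\alpha\in H^0(\Omega^b_{Y_F}).
\]
In case (I), $\beta$ is a non-zero section of $\omega_{Y_F}$. This is
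impossible, since $a\geq0$. So we are in case (II).

The map $x$ is not constant on the components of a general fiber of $\psi$.
Hence
\[
\beta\wedge(A\,dB-B\,dA)
\]
is a non-zero section of $\omega_{Y_F}(2)$, and so $a\leq1$. Lemma \ref{small}
now shows that $x(Y_F)$ is covered by rational normal curves of some degree
$e$. This finishes the proof if $a=0$.

Let $a=1$. We must show that $e=1$. Let $D$ be the divisor $\{A=0\}$ on $Y_F$,
which is smooth by Bertini's theorem. The residue sequence
\[
0\to\omega_{Y_F}\to\omega_{Y_F}(1)\to\omega_D\to0,
\]
Serre duality and Hodge symmetry give
\begin{equation}
h^0(\omega_D)\leq h^1(\omega_{Y_F})=h^0(\Omega^{k-1}_{Y_F}).  \label{residue}
\end{equation}
Let $R\cong\PP^1$ be a component of a general fiber of $\psi|_{Y_F}$. Its
normal bundle is trivial, so there is an exact sequence
\[
0\to\OO_R\to\Omega^{k-1}_{Y_F}|_R\to\OO_R(-2)^{\oplus(k-1)}\to0,
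\]
and $\beta$ generates the subbundle. So every holomorphic $(k-1)$-form on
$Y_F$ has the shape $h\beta$, where $h$ is a rational function that is
constant on the general $R$. The divisor $D$ meets $R$ transversally in $e$
points, and each component of $D$ meets the general $R$. Hence the restriction
map $H^0(\Omega^{k-1}_{Y_F})\to H^0(\omega_D)$ is injective. By
\eqref{residue} it is bijective.

The section $\Ch(A,B)$ vanishes wherever $A(x)=B(x)=0$, and the divisor of $B$
on $D$ is reduced. So for every $B'\in M^1$ the form $(B'/B)\beta|_D$ is
holomorphic. It is therefore equal to $h\beta|_D$ for some $h$ as above. This
means that $B'/B$ takes the same value at all the points of $D\cap R$, for
every $B'$. These points have distinct images in $\PP^n$, so $e=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MC}]
Here \eqref{range} holds with $a=-1$. If $h^0(\omega_{Y_F}(-1))\neq0$, then the
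canonical map of $Y_F$ is birational, because $x$ is. Otherwise Propositions
\ref{first} and \ref{form} apply. In case (I), the map $\psi|_{Y_F}$ is
generically finite and $\omega_{Y_F}\otimes L^{-1}$ has a non-zero section, so
the canonical map is generically finite. In case (II), the subvariety is
covered by rational normal curves by Lemma \ref{small}.
\end{proof}

\begin{remark}\label{barrier}
We made no attempt to optimize the constant $5$, but the order $\sqrt n$ is
built into the method. In Step 1 of Proposition \ref{first} we need
$\binom{u+2}2>n-k$, so that $Z_y$ contains no surface. In Proposition
\ref{form} we need $\binom{s+1}2$ to exceed about twice the rank $q$, which
can be of order $n$. Both $u$ and $s$ must fit into $m=d+a-n-1$.
\end{remark}

\end{document}
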